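\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bK}{\mathbb K}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\vf}{\mathbf f}
\newcommand{\vt}{\mathbf t}
\newcommand{\vy}{\mathbf y}
\newcommand{\vW}{\mathbf W}
\newcommand{\vtau}{\boldsymbol\tau}
\newcommand{\ord}{\operatorname{ord}}

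\begin{document}

\title[Thue's Fundamentaltheorem over number fields]{Thue's Fundamentaltheorem over All Number Fields: The Optimal Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Voutier used Thue's Fundamentaltheorem to obtain effective irrationality measures, over $\bQ$ and imaginary quadratic fields, for M\"obius transforms of $W^{1/n}$ with $W$ near $1$. We prove an effective lower bound for linear forms in any number of variables, with coefficients generated by any number of such radicals, over an arbitrary number field. The radicands must have large height $H$, but need only be within $H^{-\eta}$ of $1$ for some $\eta>0$. The constants are independent of the field. We show that the exponent is best possible for bounds of this kind: for every $n\geq3$ in the case of two variables, and for all large $n$ in general.
\end{abstract}

\maketitle

\section{Introduction}

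\subsection{Background}

The theorems of Roth and Schmidt give the correct exponents for approximation to algebraic numbers, but their proofs do not give the constants. The hypergeometric method of Thue, Siegel and Baker \cite{Baker1}, refined by Chudnovsky \cite{Chud1}, gives both an exponent and a constant for special numbers. Voutier \cite[Theorem~2.1]{V1} put it in a general form. He considered
\begin{equation}
\label{eq:A}
\cA(x)=\frac{\beta_1(x-\beta_2)W^{1/n}-\beta_2(x-\beta_1)}{(x-\beta_2)W^{1/n}-(x-\beta_1)},
\qquad
W=-\frac{\gamma_1(x-\beta_1)^n}{\gamma_2(x-\beta_2)^n}.
\end{equation}
Here $\bK$ is $\bQ$ or an imaginary quadratic field, $x\in\bK$, and the pairs $(\beta_i,\gamma_i)$ are either defined over $\bK$ or conjugate in a quadratic extension of $\bK$. He proved that $|\cA(x)-p/q|>c^{-1}|q|^{-\kappa-1}$ for integers $p$ and $q\neq0$ of $\bK$, provided that a certain quantity $E$ exceeds $1$. The numbers $c$ and $\kappa$ are explicit and do not involve the discriminant of $\bK$. See \cite{V2} for better values of $c$.

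Suppose, for example, that $W=Z/U$ with coprime positive integers satisfying $U-Z=U^{1-\eta}$. As $U\to\infty$, the condition $E>1$ becomes $\eta>1/2$, and $\kappa+1$ tends to $2\eta/(2\eta-1)$. For these rational $W$, Bombieri and Mueller \cite{BM} reached the limit $2/\eta$ by means of the Thue--Siegel principle, which is also available over number fields \cite{Bom,BPV}. Linear forms in logarithms \cite{Bug} and holonomy bounds \cite{CDT} give larger exponents, but apply to much smaller $U$.

Linear forms in more variables, and several radicals, have been treated by simultaneous Pad\'e approximation \cite{Baker2,Chud1,Osg,Ric} and by its extension to algebraic functions \cite{Chud2}. These methods need $\eta$ to be fairly close to $1$. Related effective bounds for one-parameter families of norm forms are in \cite{AMZ}.

Finally, two proofs of effective forms of Vojta's conjecture for points of bounded degree were announced in December 2026; see the account in \cite{Rep}. We do not use them. If correct, they should make the exponents of Roth and Schmidt effective over any fixed field. However, Vojta's inequality contains the discriminant of the field, and its constant depends on the degree.

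\subsection{The Present Work}

We ask what form Voutier's theorem takes when $\bK$ is an arbitrary number field and the constants may not depend on $\bK$ at all.

Theorem~\ref{thm:main} gives such a bound for $m$ radicals, for any linear form in $N+1$ variables with coefficients in the field they generate, and for any finite set of places. There is no condition like $E>1$: every $\eta>0$ is allowed. The exponent, $\mu_{m,N}(\eta)$, is less than $eN\eta^{-m}$ and tends to Schmidt's value $N+1$ as $\eta\to1$. When $m=N=1$ it is the exponent $2/\eta$ of Bombieri and Mueller, for which we claim no novelty.

One would most like to have the exponent $N+1+\varepsilon$ for every $\eta$. This is false. Theorem~\ref{thm:optimal} shows that our exponent cannot be lowered at all. As far as we know, this is new even for $m=N=1$.

Our constants are effective, but we have not evaluated them, and the height of $W$ must be large. So the numerical results of \cite{V1} for individual numbers of small height are not superseded.

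Several ideas in the proofs are borrowed. The Thue--Siegel principle supplies the overall plan. The induction on the dimension, and the use of filtrations, come from Faltings \cite{Fal} and Faltings and W\"ustholz \cite{FW}. For optimality we read our own inequality as saying that a certain divisor is nef, as Esnault and Viehweg \cite{EV} did with Dyson's lemma.

\subsection{Structure of this paper}

The results are stated in Section~2. Section~3 records the properties of the exponent, and Section~4 contains four diophantine lemmas. In Section~5 we prove the inequality on which both theorems rest. The theorems are proved in Sections~6 and~7, and the corollaries in Section~8.

\subsection{Notation}

For a place $v$ of a number field $\bK$, let $|\cdot|_v$ be the absolute value on $\overline{\bK}_v$ that extends the ordinary or the $p$-adic one on $\bQ$, and put $d_v=[\bK_v:\bQ_v]/[\bK:\bQ]$. If $\cF$ is a finite family of numbers or polynomials, then $|\cF|_v$ is the largest absolute value of any of its coefficients. We put
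\[
h(\cF)=\sum_v d_v\log|\cF|_v,\qquad h^+(\cF)=\sum_v d_v\log^+|\cF|_v,\qquad H(\cF)=e^{h(\cF)}.
\]
Thus $h$ is invariant under scaling, and $h=h^+$ if some coefficient is $1$.

Write $r_+=\max(r,0)$. For positive integers $m$ and $N$, for $a>0$ and for $0<\eta\leq1$, define
\begin{align}
b_{m,N}(a)&=\left(N\int_0^1(a-r)_+^m(1-r)^{N-1}\,dr\right)^{1/m},\nonumber\\
\frac1{\mu_{m,N}(\eta)}&=\sup_{a>0}\left(a-\frac{b_{m,N}(a)}{\eta}\right).\label{eq:mu}
\end{align}
For a complex number $W$, $W^{1/n}$ is the principal root.

\section{Results}

Let $\bK$ be any number field and let $\vW=(W_1,\dots,W_m)\in(\bK^*)^m$, with $\vW\neq\mathbf1=(1,\dots,1)$. For each place $v$, let $\alpha_{i,v}\in\overline{\bK}_v$ be an $n$-th root of $W_i$ nearest to $1$. Let $\vf=(f_0,\dots,f_N)$ be polynomials over $\bK$ in $m$ variables, of degree at most $d$, and put
\[
L_v(\vy)=\sum_{j=0}^N f_j(\alpha_{1,v},\dots,\alpha_{m,v})\,y_j.
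\]

\begin{thm}
\label{thm:main}
Let $m,N,d\geq1$, $n\geq2$, $0<\eta\leq1$ and
\[
\mu>\min\left(n^m,\mu_{m,N}(\eta)\right).
\]
There is an effectively computable $C$, depending only on $m,N,d,n,\eta$ and $\mu$, with the following property.

Let $\bK$, $\vW$ and $\vf$ be as above. Let $S$ be a finite set of places of $\bK$, with weights $\rho_v>0$ such that $\sum_{v\in S}d_v\rho_v=1$. Suppose that $H\geq\max(C,H(1,\vW))$ and that
\[
|\vW-\mathbf1|_v\leq H^{-\eta\rho_v}\qquad(v\in S).
\]
If $\vy\in\bK^{N+1}$ and $L_v(\vy)\neq0$ for all $v\in S$, then
\begin{equation}
\label{eq:main}
\frac{|L_v(\vy)|_v}{|L_v|_v|\vy|_v}>\left\{\bigl(H\cdot H(\vf)\bigr)^{C}H(\vy)^{\mu}\right\}^{-\rho_v}
\end{equation}
for at least one $v\in S$.
\end{thm}

The number $n^m$ is Liouville's exponent. For the other exponent, we have
\begin{gather}
N+1=\mu_{m,N}(1)\leq\mu_{m,N}(\eta)\leq N\left(\frac{m+1}{m\eta}\right)^m,\label{eq:mu-bounds}\\
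\frac1{\mu_{1,N}(\eta)}=1-\frac{N}{(N+1)\eta}\left(1-(1-\eta)^{1+1/N}\right).\label{eq:mu-one}
\end{gather}
For $N=1$, the upper bound in \eqref{eq:mu-bounds} is an equality whenever it is at least $m+1$. For instance, $\mu_{1,1}(\eta)=2/\eta$, $\mu_{1,2}(1/2)=3+3\sqrt2$ and $\mu_{2,1}(1/2)=9$.

Our second theorem shows that no smaller exponent will do, even when $S$ is the set of archimedean places and every $\rho_v$ is $1$.

\begin{thm}
\label{thm:optimal}
Let $m,N\geq1$ and $0<\eta<1$. Suppose either that $N=1$ and $n^m\geq3$, or that $n$ is sufficiently large in terms of $m$, $N$ and $\eta$. Let $C>0$ and
\[
0<\mu<\min\left(n^m,\mu_{m,N}(\eta)\right).
\]
Then there is a sequence of number fields $\bK$ of bounded degree, with points $\vW\in(\bK^*)^m$ and $\vy\in\bK^{N+1}$, such that $H=H(1,\vW)\to\infty$ and, under every embedding of $\bK$ in $\bC$, we have $\max_i|W_i-1|\leq H^{-\eta}$ and
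\[
0<\Bigl|\sum_{j=0}^Ny_j\bigl(W_1^{1/n}+\dots+W_m^{1/n}\bigr)^j\Bigr|<H^{-C}H(\vy)^{-\mu}\max_j|y_j|.
\]
\end{thm}

\begin{rem}
In particular, the critical exponent for approximation to $W^{1/n}$, uniformly over all number fields, is exactly $\min(n,2/\eta)$. For $N\geq2$ and small $n$ we do not determine the critical exponent.
\end{rem}

We give two corollaries. The first concerns the numbers of \cite{V1}; the case $N=1$ is an irrationality measure.

\begin{cor}
\label{cor:one}
Let $\mu>\mu_{1,N}(\eta)$. There is an effectively computable $C=C(n,N,\eta,\mu)$ such that the following holds. Let $\bK$, $W$ and $\cA(x)\neq\infty$ be as in \eqref{eq:A}, with $H(1,W)\geq C$ and
\[
\max(|1-W|,|1-1/W|)\leq H(1,W)^{-\eta}.
\]
Let $P$ be a polynomial of degree at most $N$ whose coefficients are integers of $\bK$, with largest absolute value $\|P\|$. Then either $P(\cA(x))=0$ or
\[
|P(\cA(x))|>\bigl(H(1,W)H(1,x,\beta_1,\beta_2)\bigr)^{-C}\|P\|^{1-\mu}.
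\]
\end{cor}

\begin{cor}
\label{cor:two}
Let $\mu>\mu_{m,N}(\eta)$. Let $U,Z_1,\dots,Z_m$ be positive integers with $0<U-Z_i\leq U^{1-\eta}$, where $U$ exceeds an effectively computable number depending only on $m,N,n,\eta$ and $\mu$. For any $\theta_0,\dots,\theta_N$ in the field generated by the $(Z_i/U)^{1/n}$, there is an effectively computable $c>0$ such that
\[
|y_0\theta_0+\dots+y_N\theta_N|>c\,\bigl(\max_j|y_j|\bigr)^{1-\mu}
\]
for all rational integers $y_j$ for which the left side is not zero.
\end{cor}

\section{The Exponent}

\begin{lem}
\label{lem:exponent}
Write $b=b_{m,N}$.

{\rm(a)} $b(a)$ is non-decreasing in $m$ and strictly increasing in $N$. Also $b(a)>(a-1)_+$ and $b(a)\geq a-1/(N+1)$.

{\rm(b)} The function $b$ is convex and continuously differentiable, with
\begin{equation}
\label{eq:bprime}
b(a)^{m-1}b'(a)=N\int_0^{\min(a,1)}(a-r)^{m-1}(1-r)^{N-1}\,dr.
\end{equation}
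The derivative tends to $0$ as $a\to0$ and to $1$ as $a\to\infty$. If $b'(a)=\eta$, then the supremum in \eqref{eq:mu} is attained at $a$.

{\rm(c)} $\mu_{m,N}$ is continuous and non-increasing on $(0,1]$, and it satisfies \eqref{eq:mu-bounds} and \eqref{eq:mu-one}.
\end{lem}

\begin{proof}
Let $X$ be a random variable in $[0,1]$ with $\Pr(X\geq r)=(1-r)^N$. Its mean is $1/(N+1)$, and $b(a)$ is the $L^m$ norm of $(a-X)_+$. This gives (a) and the convexity, and it shows that $a-b(a)\to1/(N+1)$ as $a\to\infty$. Moreover,
\begin{equation}
\label{eq:bsmall}
b(a)^m\leq Na^{m+1}/(m+1),\quad\text{with equality if $N=1$ and $a\leq1$.}
\end{equation}
Part (b) now follows by differentiation.

As a function of $1/\eta$, the quantity \eqref{eq:mu} is a supremum of decreasing affine functions, with values in $(0,1/(N+1)]$. So it is convex and lower semicontinuous, and hence continuous. Its value at $\eta=1$ is $1/(N+1)$. The upper bound in \eqref{eq:mu-bounds}, and the case of equality, follow from \eqref{eq:bsmall} with $a=\frac{m+1}N\bigl(\frac{m\eta}{m+1}\bigr)^m$. For \eqref{eq:mu-one}, take $a=1-(1-\eta)^{1/N}$ in (b).
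\end{proof}

From now on we write $a_1=\min(a,1)$ and $a_2=a-a_1$. For $\lambda,\lambda'\geq0$ we put
\begin{equation}
\label{eq:Phi}
\Phi_a(\lambda,\lambda')=a_1\min(\lambda,\lambda')+a_2\lambda=\min_{0\leq r\leq1}\bigl((a-r)_+\lambda+r\lambda'\bigr).
\end{equation}

\section{Diophantine Lemmas}

We use the standard bounds for heights of sums and products. We also use Gelfond's inequality \cite[Theorem~1.6.13]{BG}: for a product of polynomials in $m$ variables, $|h(\prod G_i)-\sum h(G_i)|\leq m\deg\prod G_i$. By the product formula,
\begin{equation}
\label{eq:liouville}
\sum_wd_w\log^+(1/|\vtau|_w)\leq h^+(\vtau)\qquad(\vtau\in\Qb^m,\ \vtau\neq0).
\end{equation}
Throughout, $\vt=(t_1,\dots,t_m)$, and $\fm$ is the ideal $(t_1,\dots,t_m)$.

The first lemma is the absolute form of Siegel's lemma. It is what keeps discriminants out of our bounds.

\begin{lem}
\label{lem:siegel}
A homogeneous linear system over $\Qb$ in $U\geq2$ unknowns, with rank $r<U$ and family of coefficients $\cF$, has a non-zero solution over $\Qb$ of height at most
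\[
\frac r{U-r}\bigl(h^+(\cF)+\log U\bigr)+\log U.
\]
\end{lem}

\begin{proof}
By Hadamard's inequality, the space $V$ of solutions has Euclidean height $h_2(V)\leq r(h^+(\cF)+\log U)$. By Zhang's theorem on successive minima \cite{Zh}, in the form of \cite[Lemme~4.7]{DP}, $V$ contains for each $\varepsilon>0$ a non-zero vector of height at most $h_2(V)/\dim V+\frac12\log\dim V+\varepsilon$.
\end{proof}

The next lemma is a special case of the arithmetic product theorem of \cite{Fal}. We give a direct proof.

\begin{lem}
\label{lem:mult}
Let $\sigma>0$ and $Y\geq1$. Suppose that a non-constant $G\in\Qb[\vt]$ vanishes at $\vtau\in\Qb^m$ to order $\nu\geq\sigma(\deg G+h(G)/Y)$. Then $\vtau$ is a zero of a non-zero polynomial of degree $\ll1$ and height $\ll Y$. The implied constants are effective and depend only on $m$ and $\sigma$.
\end{lem}

\begin{proof}
We use induction on $m$. By Gelfond's inequality, some irreducible factor of $G$ satisfies the hypothesis with $\sigma/(m+1)$ in place of $\sigma$. So we may assume that $G$ is irreducible, of degree $\delta$. If $\nu=1$, as it must be when $m=1$, then $G$ itself will do.

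Let $\nu\geq2$. A substitution $t_i\mapsto t_i+\zeta_it_m$ $(i<m)$, with suitable roots of unity $\zeta_i$, makes a multiple of $G$ monic of degree $\delta$ in $t_m$. This substitution and its inverse change the height of a polynomial by at most a constant times its degree. So we may assume that $G$ has this form.

Let $G^*$ be the resultant of $G$ and $\partial G/\partial t_m$ with respect to $t_m$. It is non-zero, with $\deg G^*\leq\delta^2$ and $h(G^*)\ll\delta(h(G)+\delta)$. Its order at $(\tau_1,\dots,\tau_{m-1})$ is at least $\nu(\nu-1)$. Indeed, in a general plane through $\vtau$ parallel to the $t_m$-axis, the two polynomials define curves with multiplicities at least $\nu$ and $\nu-1$ at $\vtau$. Since
\[
\nu(\nu-1)\geq\nu^2/2\gg\delta(\delta+h(G)/Y)\gg\deg G^*+h(G^*)/Y,
\]
the inductive hypothesis applies to $G^*$.
\end{proof}

The point $\vy$ may satisfy polynomial relations of small height. The third lemma allows us to work modulo all of them.

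\begin{lem}
\label{lem:forms}
For $k,N\geq1$ there is an effective $c=c(k,N)$ with the following property. Let $\vy\in\Qb^{N+1}$ be non-zero, $M\geq c$ and $B_0\geq1$. There are a number $B\in[B_0,M^cB_0]$, distinct monomials $\omega_1,\dots,\omega_J$ of degree $k$, with $J\geq1$, and integers $i_1,\dots,i_J\in[0,k]$ such that:

{\rm(a)} no non-zero linear combination of the $\omega_q$ with height at most $MB$ vanishes at $\vy$;

{\rm(b)} for each integer $i\in[0,k]$, at least $(1-i/k)^NJ$ of the $i_j$ are $\geq i$;

{\rm(c)} if $\ell$ is a linear form with $h^+(\ell)\leq B_0$ and $\ell(\vy)\neq0$, then
\[
\omega_q(\vy)=\sum_{j=1}^Jc_{j,q}\psi_j(\vy)\qquad(1\leq q\leq J),
\]
where $\psi_j$ is $\ell^{i_j}$ times a monomial of degree $k-i_j$, and $h^+((c_{j,q}))\leq cB$.
\end{lem}

\begin{proof}
Let $V_i$ be the space of forms of degree $i$ over $\Qb$. Let $I_i(B)$ be the span of those which vanish at $\vy$ and have height at most $B$. These spaces increase with $B$. So for some $B=M^rB_0$, with $0\leq r\leq\sum_{i\leq k}\dim V_i$, we have $I_i(B)=I_i(MB)$ for all $i\leq k$. Call this space $I_i$, and put $\cH(i)=\dim V_i/I_i$ and $J=\cH(k)$. Choose monomials $\omega_q$ that form a basis of $V_k/I_k$. Then (a) holds.

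We have $V_1I_{i-1}\subset I_i$. Fix a monomial order, and call a monomial of degree $i$ standard if it is not the leading monomial of an element of $I_i$. There are $\cH(i)$ of these, and their divisors are standard. Count the pairs consisting of a standard monomial of degree $i$ and a variable, with the exponent of that variable as weight. Dividing by the variable gives $i\cH(i)\leq(i+N)\cH(i-1)$. Since $i/(i+N)\geq(1-1/i)^N$, we obtain
\[
\cH(k-i)\geq(1-i/k)^NJ.
\]

Let $\ell$ be as in (c). By Cramer's rule, the space $\{G\in V_{k-i}:\ell^iG\in I_k\}$ has a basis of forms of height at most $cB\leq MB$. These forms vanish at $\vy$, so the space is $I_{k-i}$. Hence the images of the spaces $\ell^iV_{k-i}$ form a decreasing filtration of $V_k/I_k$ with dimensions $\cH(k-i)$. (At least one such $\ell$ exists, namely a coordinate.) Choose the $i_j$ so that exactly $\cH(k-i)$ of them are at least $i$. Then (b) holds, and there is a basis $\psi_j$ of the stated form adapted to the filtration. Expressing the $\omega_q$ in this basis by Cramer's rule gives (c).
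\end{proof}

The last lemma is a form of Eisenstein's theorem.

\begin{lem}
\label{lem:eisenstein}
Let $F\in\Qb[\vt,z]$ have degree at most $g$, with $F(\vtau,\theta)=0$ and $F_z(\vtau,\theta)\neq0$. Let $z(\vt)\in\Qb[[\vt-\vtau]]$ be the root of $F$ with $z(\vtau)=\theta$. Then the family of all coefficients of order at most $\nu$ in $z(\vt),\dots,z(\vt)^g$ satisfies
\[
h^+\ll_{m,g}(\nu+1)\bigl(1+h(F)+h^+(\vtau,\theta)\bigr).
\]
\end{lem}

\begin{proof}
The series $Z=z(\vt)-\theta$ satisfies $Z=\sum c_{e,j}(\vt-\vtau)^eZ^j$. Here $|e|+j\leq g$, the pairs $(e,j)=(0,0)$ and $(0,1)$ are omitted, and $h^+((c_{e,j}))\ll1+h(F)+h^+(\vtau,\theta)$. By induction, a coefficient of order $i$ in $Z$ is a polynomial of degree at most $2i-1$ in the $c_{e,j}$, with non-negative integer coefficients. The sum of these integers is obtained by putting every $c_{e,j}=1$. The resulting series converges near the origin, so that sum is $e^{O(i)}$.
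\end{proof}

\section{A Thue--Siegel Inequality}

Let $F\in\Qb[\vt,z]$ be monic in $z$ and of total degree at most $g$. Let $(\vtau,\theta)$ be an algebraic zero of $F$ with $\vtau\neq0$. Let $\Xi$ be a non-empty set of at most $g$ algebraic numbers, let $\vy\in\Qb^{N+1}$, and for each $\xi\in\Xi$ let $\ell_\xi$ be a linear form over $\Qb$ with $\ell_\xi(\vy)\neq0$. Put
\[
h_0=1+h(F)+h^+(\Xi),\qquad h_1=\max_\xi h(\ell_\xi).
\]
For a place $w$ of a number field containing all the data, put
\[
\lambda_{w,\xi}=\log^+\frac1{\max(|\vtau|_w,|\theta-\xi|_w)},\qquad
\lambda'_{w,\xi}=\log^+\frac{|\ell_\xi|_w|\vy|_w}{|\ell_\xi(\vy)|_w}.
\]

\begin{prop}
\label{prop:TS}
Let $a,\varepsilon>0$. There is an effective $C=C(m,N,g,a,\varepsilon)$ such that, for every integer $s\geq C$,
\[
\sum_wd_w\max_{\xi\in\Xi}\Phi_a\Bigl(\lambda_{w,\xi},\frac{\lambda'_{w,\xi}}s\Bigr)
\leq\bigl(b_{m,N}(a)+\varepsilon\bigr)h^+(\vtau)+\frac{h(\vy)}s+C\Bigl(h_0+\frac{h_1}s\Bigr).
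\]
\end{prop}

The proof occupies the rest of this section. Write the left side as $\Lambda=\sum d_w\Lambda_w$. It does not change when the field is enlarged, which we do without comment. Implied constants are effective and depend only on $m,N,g,a$ and $\varepsilon$. We put $b=b_{m,N}(a)$ and scale each $\ell_\xi$ so that one coefficient is $1$.

\subsection{Elimination of a variable}

We use induction on $m$. By a \emph{small relation} we mean a non-zero $G\in\Qb[\vt]$ with
\[
G(\vtau)=0,\qquad\deg G\ll1,\qquad h(G)\ll h_0+h_1/s.
\]
We first show that the proposition follows whenever we find one.

If $m=1$, then $h^+(\vtau)\ll h_0+h_1/s$, while $\Lambda\leq ah^+(\vtau)$ by \eqref{eq:liouville}.

If $m\geq2$, take new coordinates $t_m$ and $t_i'=t_i-\zeta_it_m$ $(i<m)$. Choose the roots of unity $\zeta_i$ so that a constant multiple of $G$ is monic in $t_m$, and so that the image $\vtau'\in\Qb^{m-1}$ of $\vtau$ is not zero. The resultant $F'(\vt',z)$ of this monic polynomial and $F$, with respect to $t_m$, is monic in $z$ and vanishes at $(\vtau',\theta)$. It has degree $\ll1$ and height $\ll h_0+h_1/s$. Replacing $\vtau$ by $\vtau'$ increases $h^+(\vtau)$ by at most $\log2$ and decreases $\Lambda$ by at most $a\log2$. Since $b_{m-1,N}(a)\leq b$, the inductive hypothesis for $F'$ gives the result.

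Now replace $F$ by a monic irreducible factor that vanishes at $(\vtau,\theta)$, and let $g'$ be its degree in $z$. Its height is $\ll h_0$. If $F_z(\vtau,\theta)=0$, then the discriminant of $F$ is a small relation. So we may assume that $F_z(\vtau,\theta)\neq0$.

The domain $\cO=\Qb[\vt,z]/(F)$ is free over $\Qb[\vt]$ with basis $1,z,\dots,z^{g'-1}$. Degrees and heights of its elements refer to their coordinates in this basis. The series $z(\vt)$ of Lemma~\ref{lem:eisenstein} embeds $\cO$ in $\Qb[[\vt-\vtau]]$.

\subsection{Construction of the auxiliary function}

Let $s\geq m$ and put
\[
k=\lceil10/\varepsilon\rceil,\quad l=\lceil ak\rceil,\quad T=sl,\quad D=s\lceil kb+4\rceil,\quad B_0=sh_0+h_1.
\]
Apply Lemma~\ref{lem:forms} with a number $M$ to be chosen below. Until then, implied constants are independent of $M$. Let $c_{\xi,j,q}$ and $\psi_{\xi,j}$ be given by part (c) for $\ell_\xi$, and put $T_j=s(l-i_j)_+$. Write
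\[
F(0,z)=(z-\xi)^{e_\xi}R_\xi(z),\qquad R_\xi(\xi)\neq0,
\]
so that $e_\xi\geq0$ and $\sum_\xi e_\xi\leq g'$.

We seek $P_1,\dots,P_J\in\cO$, of degree at most $D$ and not all zero, such that
\begin{equation}
\label{eq:system}
G_{\xi,j}:=R_\xi(z)^T\sum_{q=1}^Jc_{\xi,j,q}P_q\in\fm^{T_j}\cO\qquad(\xi\in\Xi,\ 1\leq j\leq J).
\end{equation}
There are $g'J\binom{D+m}m\geq g'JD^m/m!$ unknowns.

To bound the rank, note that $F(0,z)\in\fm\cO$. So the multiples of $R_\xi(z)^T$ in $\cO/\fm^{T_j}\cO$ are killed by $(z-\xi)^{e_\xi T}$. They therefore lie in the generalised $\xi$-eigenspace of multiplication by $z$. Filtering by the powers of $\fm$ shows that this space has dimension $e_\xi\binom{T_j+m-1}m$. Hence the rank of \eqref{eq:system} is at most $g'\sum_j(T_j+m)^m/m!$.

Let $X$ be the random variable in the proof of Lemma~\ref{lem:exponent}. By Lemma~\ref{lem:forms}(b), $i_j$ for a uniformly chosen $j$ stochastically dominates $\lfloor kX\rfloor$. Also $(l-\lfloor kX\rfloor)_+\leq k(a-X)_++2$. Minkowski's inequality now gives
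\[
\Bigl(\frac1J\sum_j(T_j+m)^m\Bigr)^{1/m}\leq s(kb+2)+m\leq s(kb+3).
\]
So the rank is at most $(kb+3)/(kb+4)$ times the number of unknowns.

Reducing $R_\xi(z)^Tz^i$ modulo the monic polynomial $F$, for $i<g'$, takes $O(s)$ steps. The result has degree $\ll s$ and $h^+\ll sh_0$. So the coefficients of the system have $h^+\ll B$. Lemma~\ref{lem:siegel} gives a solution which, after scaling, satisfies
\begin{equation}
\label{eq:heights}
h^+((P_q))\ll B,\qquad h^+((G_{\xi,j}))\ll B,\qquad\deg G_{\xi,j}\ll s.
\end{equation}
We now fix $M$ so large that the first bound gives $h^+((P_q))\leq MB$. Then $B\ll B_0$. Put
\[
P=\sum_q\omega_q(\vy)P_q\in\cO.
\]
Each coefficient of $P$ is the value at $\vy$ of a combination of the $\omega_q$ of height at most $MB$, and these combinations are not all zero. So $P\neq0$, by Lemma~\ref{lem:forms}(a). Let $\nu$ be the order of $P$ in $\Qb[[\vt-\vtau]]$, and let $\Delta\neq0$ be one of its coefficients of order $\nu$.

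\subsection{Estimates}

In this subsection $\epsilon_w$ denotes non-negative numbers, not always the same, with
\[
\sum_wd_w\epsilon_w\ll B+(\nu+1)(h^+(\vtau)+h_0).
\]
By \eqref{eq:heights} and Lemma~\ref{lem:eisenstein}, at every place
\begin{equation}
\label{eq:trivial}
\log|\Delta|_w\leq D\log^+|\vtau|_w+k\log|\vy|_w+\epsilon_w.
\end{equation}

Suppose that $\Lambda_w>0$, and let $\xi$ attain the maximum that defines it. Then $|\vtau|_w<1$ and $|\theta-\xi|_w<1$. We use the identity
\[
R_\xi(z)^TP=\sum_j\psi_{\xi,j}(\vy)G_{\xi,j}.
\]
On the left, the coefficient in the position of $\Delta$ is $R_\xi(\theta)^T\Delta$. On the right,
\[
\log|\psi_{\xi,j}(\vy)|_w\leq k\log|\vy|_w-i_j\lambda'_{w,\xi}+\epsilon_w.
\]
The coordinates of $G_{\xi,j}$ lie in $\fm^{T_j}$. So the coefficients of order at most $\nu$ in its expansion have absolute value at most $|\vtau|_w^{T_j-\nu}e^{\epsilon_w}$. By \eqref{eq:liouville}, the factor $|\vtau|_w^{-\nu}$ can be absorbed in $e^{\epsilon_w}$. By \eqref{eq:Phi}, $T_j\lambda_{w,\xi}+i_j\lambda'_{w,\xi}\geq sk\Lambda_w$. Therefore
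\begin{equation}
\label{eq:small}
\log|R_\xi(\theta)^T\Delta|_w\leq k\log|\vy|_w-sk\Lambda_w+\epsilon_w.
\end{equation}

To remove the factor $R_\xi(\theta)^T$, write $1=R_\xi(z)/R_\xi(\xi)+(z-\xi)R^*_\xi(z)$ and put $z=\theta$. Since $|\theta-\xi|_w<1$, this gives
\[
\max\bigl(|R_\xi(\theta)|_w,|\theta-\xi|_w\bigr)\geq e^{-\phi_w},
\]
where $\phi_w\geq0$ and $\sum d_w\phi_w\ll h_0$. If $|R_\xi(\theta)|_w\geq e^{-\phi_w}$, we use \eqref{eq:small}. Otherwise $\lambda_{w,\xi}\leq\phi_w$, so that $sk\Lambda_w\leq T\phi_w$, and we use \eqref{eq:trivial}. As $Th_0\ll B$, in both cases
\[
\log|\Delta|_w\leq D\log^+|\vtau|_w+k\log|\vy|_w-sk\Lambda_w+\epsilon_w.
\]
By \eqref{eq:trivial}, this also holds when $\Lambda_w=0$.

We have $D/(sk)\leq b+\varepsilon/2$, so the product formula gives
\[
\Lambda\leq\Bigl(b+\frac\varepsilon2\Bigr)h^+(\vtau)+\frac{h(\vy)}s+O\Bigl(\frac Bs+\frac{\nu+1}s\bigl(h^+(\vtau)+h_0\bigr)\Bigr).
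\]
This proves the proposition if $\nu+1\leq\sigma s$, for a small enough constant $\sigma>0$.

\subsection{The order of vanishing}

It remains to find a small relation when $\nu+1>\sigma s$. Renumber so that $P_1,\dots,P_r$ is a basis of the $\Qb$-span of the $P_q$.

Some generalised Wronskian $\Omega=\det(\partial^{e_i}P_q)_{i,q\leq r}$, formed with partial derivatives in $\vt$ of order less than $r$, is non-zero. Indeed, consider the span, over the fraction field of $\cO$, of the derivatives of order at most $i$ of the vector $(P_1,\dots,P_r)$. It grows strictly with $i$ until it is stable under differentiation. A stable subspace has a basis of constant vectors, so by linear independence it is the whole space.

Since $P$ is a non-zero linear combination of $P_1,\dots,P_r$, the order of $\Omega$ is at least $\nu-J$. From $\partial z/\partial t_i=-F_{t_i}/F_z$ we see that $F_z^{2J^2}\Omega$ lies in $\cO$, with degree $\ll s$ and $h^+\ll B$. Its norm $G\in\Qb[\vt]$ is non-zero, satisfies the same bounds, and is divisible by it in $\cO$. So $G$ vanishes at $\vtau$ to order at least $\nu-J\geq\sigma s/2$, once $s$ is large. Lemma~\ref{lem:mult} with $Y=B/s$ gives a small relation. This completes the proof of Proposition~\ref{prop:TS}. \qed

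\section{Proof of Theorem~\ref{thm:main}}

We first apply Proposition~\ref{prop:TS} to radicals. In the notation of Section~2, put
\[
\lambda_v=\log^+\frac1{|\vW-\mathbf1|_v},\qquad\lambda'_v=\log^+\frac{|L_v|_v|\vy|_v}{|L_v(\vy)|_v}.
\]

\begin{lem}
\label{lem:radicals}
Let $a,\varepsilon>0$. There is an effective $C_1=C_1(m,N,d,n,a,\varepsilon)$ such that, if $L_v(\vy)\neq0$ for all $v\in S$ and $s\geq C_1$ is an integer, then
\[
\sum_{v\in S}d_v\Phi_a\Bigl(\lambda_v,\frac{\lambda'_v}s\Bigr)
\leq\bigl(b_{m,N}(a)+\varepsilon\bigr)h^+(\vW)+\frac{h(\vy)+C_1h(\vf)}s+C_1.
\]
Moreover, $\sum_{v\in S}d_v\lambda'_v\leq n^mh(\vy)+C_1(1+h^+(\vW)+h(\vf))$.
\end{lem}

\begin{proof}
Choose $u_i\in\Qb$ with $u_i^n=W_i$, and put $\vtau=\vW-\mathbf1$ and $\theta=\sum n^iu_i$. Let $\zeta$ run through the $m$-tuples of $n$-th roots of unity. The numbers $\xi=\sum n^i\zeta_i$ are distinct, because two different $n$-th roots of unity are at least $4/n$ apart. Put
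\[
F(\vt,z)=\prod_\zeta\Bigl(z-\sum_in^i\zeta_i(1+t_i)^{1/n}\Bigr)\in\bZ[\vt,z],
\]
so that $F(\vtau,\theta)=0$. Let $\ell_\xi(\vy)=\sum_jf_j(u_1/\zeta_1,\dots,u_m/\zeta_m)y_j$, and let $\Xi$ consist of those $\xi$ with $\ell_\xi(\vy)\neq0$. Then $h_0\ll1$ and $h_1\ll1+h^+(\vW)+h(\vf)$.

Let $w$ lie above $v\in S$. Under a corresponding embedding in $\overline{\bK}_v$, we have $\alpha_{i,v}=u_i/\zeta_i$ for some $\zeta$. Then $\ell_\xi$ becomes $L_v$, so $\xi\in\Xi$ and $\lambda'_{w,\xi}=\lambda'_v$.

For any $n$-th root of unity $\zeta_0$, the choice of $\alpha_{i,v}$ gives $|\alpha_{i,v}-\zeta_0|_v\geq|\alpha_{i,v}-1|_v$. Hence $|\alpha_{i,v}-\zeta_0|_v\geq|1-\zeta_0|_v/c_v$, where $c_v=2$ if $v$ is archimedean and $c_v=1$ otherwise. Multiplying over $\zeta_0\neq1$, we find that
\[
|u_i-\zeta_i|_w=|\alpha_{i,v}-1|_v\leq c_v^{n-1}|n|_v^{-1}|W_i-1|_v.
\]
So $\lambda_{w,\xi}\geq\lambda_v-\phi_v$, where $\phi_v\geq0$ and $\sum d_v\phi_v\ll1$. The first assertion now follows from Proposition~\ref{prop:TS} with $\varepsilon/2$. The term $O(h^+(\vW)/s)$ that comes from $h_1$ is at most $\varepsilon h^+(\vW)/2$ for large $s$.

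For the second assertion, the product formula gives $\sum_wd_w\lambda'_{w,\xi}\leq h(\ell_\xi)+h(\vy)+\log(N+1)$. We sum this over $\xi\in\Xi$.
\end{proof}

Now suppose that \eqref{eq:main} fails for every $v\in S$. Then $\lambda'_v\geq\rho_vV$, where
\[
V=C(\log H+h(\vf))+\mu h(\vy).
\]
If $\mu>n^m$, this contradicts the second part of the lemma for large $C$.

If $\mu>\mu_{m,N}(\eta)$, choose $a$ and $\varepsilon$ with $a-(b_{m,N}(a)+\varepsilon)/\eta>1/\mu$. Take $C\geq\mu C_1+1$ and put $s=\lfloor V/(\eta\log H)\rfloor\geq C-1$. Both $\lambda_v$ and $\lambda'_v/s$ are at least $\eta\rho_v\log H$. So the lemma gives
\[
a\eta\log H\leq(b_{m,N}(a)+\varepsilon)\log H+\frac V{\mu s}+C_1.
\]
As $V<(s+1)\eta\log H$, it follows that
\[
a-\frac{b_{m,N}(a)+\varepsilon}\eta\leq\frac1\mu\Bigl(1+\frac1{C-1}\Bigr)+\frac{C_1}{\eta\log C}.
\]
This is false for large $C$, and the theorem is proved. \qed

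\section{Proof of Theorem~\ref{thm:optimal}}

Our examples will be points on a curve in $\bP^m\times\bP^N$. Lemma~\ref{lem:radicals} will show that a certain divisor on a blow-up is nef. Its top self-intersection is almost zero, so a complete intersection curve cut out by nearby ample divisors comes close to equality in the lemma. All varieties are over $\Qb$.

\subsection{From curves to points}

\begin{lem}
\label{lem:special}
Let $\Gamma$ be a smooth irreducible projective curve, and let $\fd=\sum\fd_\fp\fp$ be a non-zero effective divisor with rational coefficients. Choose local parameters $\pi_\fp$ at the points of its support, and a number field $\bK_0$ over which all these data are defined. There is a sequence of points $q\in\Gamma(\Qb)$ of bounded degree, with real numbers $Y\to\infty$, such that:

{\rm(a)} for each morphism $\varphi$ from $\Gamma$ to a projective space,
\[
h(\varphi(q))=\bigl(\deg\varphi^*\cO(1)/\deg\fd+o(1)\bigr)Y;
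\]

{\rm(b)} under each embedding of $\bK_0(q)$ in $\bC$, the point $q$ is at distance $o(1)$ from some $\fp$ in the support of $\fd$, and $\fd_\fp\log(1/|\pi_\fp(q)|)=Y+O(1)$.
\end{lem}

\begin{proof}
By the Riemann--Roch theorem, some $f\in\bK_0(\Gamma)$ has polar divisor exactly $r\fd$, for a positive integer $r$. For $j=1,2,\dots$, take $q$ with $f(q)=j$ and put $Y=(\log j)/r$. Part (b) is then clear. Part (a) holds because heights on a curve are asymptotically proportional to the degrees of their divisors \cite[Proposition~B.3.5]{HS}.
\end{proof}

\subsection{Choice of $a$}

Write $b=b_{m,N}$. We claim that there is a rational $a>0$ such that $\eta'=b'(a)$ satisfies $\eta<\eta'<1$ and $\mu<\mu_{m,N}(\eta')$, and such that
\begin{equation}
\label{eq:ncond}
a_2+\frac{a_1N}n\leq b(a),\qquad b_{m,N-j}(a)+\frac{aj}n\leq b(a)\quad(0\leq j<N).
\end{equation}

By Lemma~\ref{lem:exponent}(b) and (c), the conditions on $\eta'$ can be met with $\eta'<(1+\eta)/2$. Then $a$ lies in a compact subset of $(0,\infty)$ that depends only on $m$, $N$ and $\eta$. So \eqref{eq:ncond} holds for large $n$, by Lemma~\ref{lem:exponent}(a).

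If $N=1$ and $n^m\geq3$, we choose $a$ instead so that $\mu<\mu_{m,1}(\eta')<n^m$. This is possible by continuity, since $\mu_{m,1}(1)=2$. Only the first inequality in \eqref{eq:ncond} needs checking. If $a\geq1$, then $b(a)\geq a-1/2\geq a_2+1/n$. If $a\leq1$, then \eqref{eq:bsmall} gives $\mu_{m,1}(\eta')=(m+1)/a$ and $b(a)/a=\mu_{m,1}(\eta')^{-1/m}>1/n$. This proves the claim.

\subsection{A nef divisor}

On $\bP^m\times\bP^N$ use the coordinates $(1:\vW)$ and $\vy$, and put $t_i=W_i-1$. Expanding by the binomial series, let
\[
L=\sum_{j=0}^Ny_j\Bigl(\sum_{i=1}^m(1+t_i)^{1/n}\Bigr)^j.
\]
For a positive integer $s$, consider the ideal sheaves $\cI=\fm^s+(L)$ and $\fm^s$, both trivial away from $\vt=0$. In the definition of $\cI$ we may replace $L$ by its truncation $L_s$ modulo $\fm^s$.

Let $\mathcal X$ be the blow-up of the product $\cI\fm^s$. It is an irreducible projective variety, on which $\cI$ and $\fm^s$ define effective Cartier divisors $\cE$ and $\cE'$. Let $A_1$ and $A_2$ be the pull-backs of the two hyperplane classes. For rational $\beta>b(a)$, put
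\[
\cM=s\beta A_1+A_2-a_1\cE-a_2\cE'.
\]

\begin{lem}
\label{lem:nef}
For fixed $\beta$ and all large $s$, the divisor $\cM$ is nef.
\end{lem}

\begin{proof}
Let $\Gamma\to\mathcal X$ be a morphism from a smooth irreducible projective curve, and put $\delta_i=A_i\cdot\Gamma$. If $\Gamma$ does not meet the fibre $\vt=0$, then clearly $\cM\cdot\Gamma\geq0$. The same is true if $\Gamma$ lies in that fibre, because $A_2$, $A_2-\cE$ and $-\cE'$ are generated by their sections over affine $\vt$-space, and $a_1\leq1$.

In the remaining case, we replace $\Gamma$ by a finite cover on which $W_i=u_i^n$. The morphism $(1:u_1:\dots:u_m)$ has degree $\delta_1/n$. For an $m$-tuple $\zeta$ of $n$-th roots of unity, let $\Gamma_\zeta$ be the set of points where $u=\zeta$. Write $\ord_\fp\vt=\min_i\ord_\fp t_i$. Intersecting with general hyperplanes through $\zeta$ and through $\mathbf1$ gives
\begin{equation}
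\label{eq:mult}
\sum_{\fp\in\Gamma_\zeta}\ord_\fp\vt\leq\frac{\delta_1}n,\qquad\cE'\cdot\Gamma\leq s\delta_1.
\end{equation}

Put $\theta_\zeta=\sum u_i/\zeta_i$ and $\Pi(Z)=\sum y_jZ^j\in\Qb(\Gamma)[Z]$. At $\fp\in\Gamma_\zeta$, scale $\Pi$ so that its coefficients are regular and do not all vanish. There $L=\Pi(\theta_\zeta)$, the multiplicity of $\cE$ is $\min(s\ord_\fp\vt,\ord_\fp L)$, and that of $\cE'$ is $s\ord_\fp\vt$.

Call $\zeta$ degenerate if $\Gamma_\zeta$ is non-empty and $\Pi(\theta_\zeta)$ is identically zero. At a point of $\Gamma_\zeta$ we have $\theta_\zeta=m$, while $\theta_{\zeta'}\neq m$ for $\zeta'\neq\zeta$. So the degenerate $\zeta$ give distinct roots of $\Pi$. Let $j\leq N$ be their number, and write
\[
\Pi(Z)=\Pi^*(Z)\prod_{\zeta\ \mathrm{degenerate}}(Z-\theta_\zeta).
\]
By Gauss's lemma, the coefficients of $\Pi^*$ define a morphism to $\bP^{N-j}$ of degree at most $\delta_2$. For the same reason, replacing $\Pi$ by $\Pi^*$ does not change $\ord_\fp L$ on the non-degenerate $\Gamma_\zeta$.

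If $j=N$, then $\cE$ meets $\Gamma$ only in the degenerate $\Gamma_\zeta$. By \eqref{eq:mult} and \eqref{eq:ncond},
\[
(a_1\cE+a_2\cE')\cdot\Gamma\leq(a_1N/n+a_2)s\delta_1\leq s\beta\delta_1,
\]
as required.

If $j<N$, let $\fd$ be the part of $(a_1\cE+a_2\cE')|_\Gamma$ supported on the non-degenerate $\Gamma_\zeta$. Its coefficients are $\fd_\fp=\Phi_a(s\ord_\fp\vt,\ord_\fp L)$. Put $\varepsilon=\beta-b(a)$. We claim that
\begin{equation}
\label{eq:degd}
\deg\fd\leq\bigl(b_{m,N-j}(a)+\varepsilon\bigr)s\delta_1+\delta_2.
\end{equation}
We may assume that $\fd\neq0$. Take the points $q$ of Lemma~\ref{lem:special}. Apply Lemma~\ref{lem:radicals}, with $N-j$ in place of $N$, to $\vW(q)$ and the coefficients of $\Pi^*$ at $q$. Here $f_i$ is the $i$-th power of the sum of the variables, and $S$ is the set of archimedean places of $\bK_0(q)$. The lower bound that this requires for $s$ is independent of $\Gamma$, because $C_1$ is independent of the field.

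By Lemma~\ref{lem:special}(b), for large $Y$ and each $v\in S$ the linear form does not vanish, and $\Phi_a(\lambda_v,\lambda'_v/s)=Y/s+O(1)$. By part (a), therefore,
\[
\frac Ys\leq\frac{(b_{m,N-j}(a)+\varepsilon)\delta_1+\delta_2/s}{\deg\fd}\,Y+o(Y).
\]
This proves \eqref{eq:degd}. By \eqref{eq:mult}, the degenerate $\Gamma_\zeta$ contribute at most $ajs\delta_1/n$ to $(a_1\cE+a_2\cE')\cdot\Gamma$. So \eqref{eq:ncond} gives $\cM\cdot\Gamma\geq0$.
\end{proof}

\subsection{Intersection numbers}

For the moment regard $\beta$, $a_1\in[0,1]$ and $a_2\geq0$ as independent variables. We claim that
\begin{equation}
\label{eq:volume}
\cM^{m+N}=\binom{m+N}ms^m\Bigl(\beta^m-N\int_0^1\bigl(a_2+(a_1-r)_+\bigr)^m(1-r)^{N-1}\,dr\Bigr).
\end{equation}
By continuity we may take all three variables positive and rational. For large and sufficiently divisible $k$, the direct image of $\cO(-ka_1\cE-ka_2\cE')$ is $\cI^{ka_1}\fm^{ska_2}$, and the higher direct images vanish \cite[Lemma~5.4.24]{Laz}.

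In the coordinates $\vt,L_s,y_1,\dots,y_N$ this ideal is generated by monomials. As a sheaf on $\bP^N$, the quotient by it is a direct sum of copies of $\cO_{\bP^N}$ and of sheaves $\cO_{\bP^N}/(L_s^i)$ with $i\leq k$. So the Euler characteristic of its $k$-th twist is the number of monomials of degree $k$ in $L_s,y_1,\dots,y_N$, and of any degree in $\vt$, outside the ideal. With $T_i=s(ka_2+(ka_1-i)_+)$, this gives
\[
\chi(k\cM)=\binom{ks\beta+m}m\binom{k+N}N-\sum_{i=0}^k\binom{T_i+m-1}m\binom{k-i+N-1}{N-1}.
\]
Since $\chi(k\cM)=\cM^{m+N}k^{m+N}/(m+N)!+O(k^{m+N-1})$, we obtain \eqref{eq:volume}.

Now differentiate \eqref{eq:volume} with respect to each variable, and return to our values of $a_1$ and $a_2$. Put $\gamma=\cM^{m+N-1}$ and $K=\binom{m+N-1}{N}s^m$. Using \eqref{eq:bprime}, we find that
\[
sA_1\cdot\gamma=K\beta^{m-1},\qquad\cE\cdot\gamma=Kb(a)^{m-1}\eta',\qquad a_2\,\cE'\cdot\gamma=a_2\,\cE\cdot\gamma.
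\]
The last identity holds because $a_1=1$ whenever $a_2\neq0$. Also $\cM\cdot\gamma=K(1+N/m)(\beta^m-b(a)^m)$, and this determines $A_2\cdot\gamma$. The two ratios below are thus independent of $s$, and as $\beta\to b(a)$,
\begin{equation}
\label{eq:ratios}
\frac{\cE\cdot\gamma}{sA_1\cdot\gamma}\to\eta'>\eta,\qquad
\frac{A_2\cdot\gamma}{\cE\cdot\gamma}\to a-\frac{b(a)}{\eta'}=\frac1{\mu_{m,N}(\eta')}<\frac1\mu.
\end{equation}

\subsection{The examples}

Fix $\beta$ so that the ratios in \eqref{eq:ratios} are greater than $\eta$ and less than $1/\mu$, respectively. Then fix $s$ so large that $\cM$ is nef and
\begin{equation}
\label{eq:final}
\eta sA_1\cdot\gamma<\cE\cdot\gamma,\qquad(CA_1+\mu A_2)\cdot\gamma<\cE\cdot\gamma.
\end{equation}
The sum of $\cM$ and a small positive rational multiple of an ample divisor is ample \cite[Corollary~1.4.10]{Laz}. Intersect $m+N-1$ general members of a very ample multiple of this sum. By Bertini's theorem the result is an irreducible curve. If the perturbation is small enough, its normalisation $\Gamma$ has $A_1\cdot\Gamma>0$ and satisfies \eqref{eq:final} in place of $\gamma$.

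The product of the $n^m$ conjugates of $L$ is a non-zero polynomial in $\vW$ and $\vy$. Our general curve does not lie in its zero set. So $L$ is not identically zero near any point of $\Gamma$ above $\vt=0$.

Apply Lemma~\ref{lem:special} with $\fd=\cE|_\Gamma$, and take $\bK=\bK_0(q)$, $\vW=\vW(q)$ and $\vy=\vy(q)$. On the support of $\fd$ we have $s\ord_\fp\vt\geq\fd_\fp$ and $\fd_\fp\leq\ord_\fp L<\infty$. So under every embedding of $\bK$ in $\bC$, for large $Y$,
\[
\max_i|W_i-1|\ll e^{-Y/s},\qquad0<|L|\ll e^{-Y}\max_j|y_j|.
\]
On the other hand,
\[
\log H=\Bigl(\frac{A_1\cdot\Gamma}{\cE\cdot\Gamma}+o(1)\Bigr)Y,\qquad
h(\vy)=\Bigl(\frac{A_2\cdot\Gamma}{\cE\cdot\Gamma}+o(1)\Bigr)Y.
\]
Together with \eqref{eq:final} for $\Gamma$, these give the theorem. \qed

\section{Proof of the Corollaries}

For Corollary~\ref{cor:one}, write $\cA(x)=G_1(W^{1/n})/G_2(W^{1/n})$, where $G_1$ and $G_2$ are the linear polynomials in \eqref{eq:A}. Apply Theorem~\ref{thm:main} over $\bK(\beta_1)$, with $m=1$, $H=H(1,W)$ and $f_j=G_1^jG_2^{N-j}$. Let $\vy$ be the vector of coefficients of $P$, let $S$ be the set of archimedean places, and put $\rho_v=1$.

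If $\bK(\beta_1)\neq\bK$, then conjugation over $\bK$ sends $W$ to $1/W$ and $G_i(X)$ to $-XG_i(1/X)$. Hence at every $v\in S$ the hypothesis on $W$ holds, and $L_v(\vy)$ is a non-zero constant times $\sum\cA(x)^jy_j$. So the left side of \eqref{eq:main} is at most $|P(\cA(x))|/\|P\|$. Since $H(\vy)\leq\|P\|$ and $H(\vf)\ll_NH(1,x,\beta_1,\beta_2)^{2N}$, the corollary follows.

For Corollary~\ref{cor:two}, apply Theorem~\ref{thm:main} with $\bK=\bQ$, $S=\{\infty\}$, $W_i=Z_i/U$ and $H=U$. Each $\theta_j$ is a polynomial over $\bQ$, of degree at most $d=m(n-1)$, in the $W_i^{1/n}$. \qed

\end{document}
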